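\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PG}{\operatorname{PG}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\begin{document}

\title{Minimal blocking sets of every intermediate size in finite projective planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spectrum problem for minimal blocking sets. For a large prime $p$, we show that $\PG(2,p)$ has a minimal blocking set of every size from $2p-1$ to $M-p^{1+\varepsilon}$, where $M=p^{3/2-o(1)}$ is the largest possible size. The same holds over all fields whose characteristic is large compared to their degree. For every large prime power $q$, we obtain all sizes from $2q-1$ to $q^{6/5-\varepsilon}$. When $q$ is a square, this closes the gap between the intervals of Innamorati and Maturo and of Sz\H{o}nyi, Cossidente, G\'acs, Mengy\'an, Siciliano, and Weiner.
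\end{abstract}

\maketitle

\section{Introduction}

In what follows, $p$ is a prime, $q=p^h$ unless stated otherwise, and $\PG(2,q)$ is the projective plane over the field $\F_q$. Logarithms are natural.

A \emph{blocking set} in a projective plane is a set of points that meets every line. It is \emph{minimal} if no proper subset is a blocking set. Let $M(q)$ be the largest size of a minimal blocking set in $\PG(2,q)$. Bruen and Thas \cite{BT77} proved that $M(q)\le q\sqrt q+1$, and the Hermitian curve gives equality when $q$ is a square. At the other extreme, Blokhuis \cite{B94} proved that a minimal blocking set in $\PG(2,p)$ other than a line has at least $3(p+1)/2$ points.

The \emph{spectrum problem} asks which integers between these extremes are sizes of minimal blocking sets; it is the subject of a survey by Sz\H{o}nyi, G\'acs, and Weiner \cite{SGW03}. Two long intervals of sizes are known. Innamorati and Maturo \cite{IM91} (see also \cite{ISW91}) showed that for $q\ge4$ every integer in $[2q-1,3q-5]$ occurs. For square $q$, Sz\H{o}nyi, Cossidente, G\'acs, Mengy\'an, Siciliano, and Weiner \cite{S05} showed that every integer in
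\begin{equation}\label{eq:square}
[4q\log q,\ q\sqrt q-q+2\sqrt q]
\end{equation}
occurs. They also obtained density results for other non-prime orders.

Much less is known for prime orders. Sz\H{o}nyi \cite{S92} constructed examples of size at least a constant times $p\log p$. Only recently did Hunter, Pohoata, Verstraete, and Zhang \cite{HPVZ} prove that $M(p)\gg p^{1+c}$ for some $c>0$. For the weaker notion of an induced matching between points and lines, Pohoata \cite{P26} then reached size $p^{3/2-\varepsilon}$ for a set of primes of positive density. These results do not produce blocking sets of prescribed size, and as far as we know no interval of length much more than $q$ was known to lie in the spectrum for non-square $q$.

Our first main result shows that, for prime orders and many others, the spectrum has no gap between $2q-1$ and $(1-o(1))M(q)$.

\begin{thm}\label{thm:main}
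For every $\varepsilon>0$ there is $\delta>0$ such that the following holds. If $q=p^h$ is sufficiently large and $h\le p^\delta$, then $M(q)\ge q^{3/2-\varepsilon}$, and $\PG(2,q)$ has a minimal blocking set of size $k$ for every integer $k$ with
$$
2q-1\le k\le M(q)-q^{1+\varepsilon}.
$$
\end{thm}

Our second result needs no assumption on the field. It applies, for instance, to $q=2^h$ with $h$ prime, where the subfield construction of \cite{S05}, of size $p^{h+1}+1$, has only $2q+1$ points.

\begin{thm}\label{thm:all}
Let $\varepsilon>0$ and let $q$ be a sufficiently large prime power. Then $\PG(2,q)$ has a minimal blocking set of size $k$ for every integer $k$ with $2q-1\le k\le q^{6/5-\varepsilon}$.
\end{thm}

Together with \eqref{eq:square}, this shows that for large square $q$ every integer from $2q-1$ to $q\sqrt q-q+2\sqrt q$ occurs.

The exact value of $M(q)$ is unknown for large non-square $q$, so the upper part of the range in Theorem~\ref{thm:main} has to be reached from an extremal example about which we know nothing. The next theorem does this, and it holds in all finite projective planes.

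\begin{thm}\label{thm:top}
For every $\varepsilon>0$ there is $\delta>0$ such that the following holds. If a projective plane of sufficiently large order $q$ has a minimal blocking set of size $m$, then it has one of size $k$ for every integer $k$ with $q^{3/2-\delta}\le k\le m-q^{1+\varepsilon}$.
\end{thm}

We work throughout in the dual setting. A \emph{cover} is a set of lines whose union is the whole plane. A point is \emph{private} to a line of a cover if it lies on that line and on no other line of the cover. A cover is \emph{irredundant} if each of its lines has a private point. Irredundant covers are exactly the minimal blocking sets of the dual plane, and $\PG(2,q)$ is self-dual.

Section~\ref{sec2} shows that a suitable grid in $\F_q^2$ yields a whole interval of sizes. Section~\ref{sec3} constructs such grids in large characteristic. Section~\ref{sec4} constructs them in small characteristic by means of character sums, which proves Theorem~\ref{thm:all}. Theorems~\ref{thm:top} and~\ref{thm:main} are proved in Section~\ref{sec5}, and Section~\ref{sec6} discusses the sizes that remain undecided.

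\section{Covers built on a grid}\label{sec2}

Put $D=\lceil2000\log q\rceil+1$, and let $A,B\subseteq\F_q$. An element $s\in\F_q^*$ \emph{isolates} $a\in A$ if
$$
s(a'-a)\notin B-B\qquad\text{for all }a'\in A\setminus\{a\}.
$$
In that case, for every $b\in B$, the line of slope $s$ through $(a,b)$ contains no other point of $A\times B$. We call $A\times B$ an \emph{isolated grid} if every $a\in A$ is isolated by at least $D$ slopes. This property is inherited by subgrids.

The complement of an isolated grid is a Nikodym set. The use of Nikodym sets to bound $M(q)$ from below is due to \cite{HPVZ}. To control the size exactly, we also need private points for the lines that cover the rest of the plane, and the next lemma reserves them. A line of $\F_q^2$ is \emph{oblique} if it is neither horizontal nor vertical.

\begin{lem}\label{lem:reserve}
Let $q>2$, and let $a_0\ne a_1$ and $b_0\ne b_1$ be elements of $\F_q$. Suppose we are given at most $2q^2$ pairs $(P,\cF)$, where $P\in\F_q^2$ and $\cF$ is a set of at least $D-1$ oblique lines through $P$. Then there are functions $\alpha\colon\F_q\to\{a_0,a_1\}$ and $\beta\colon\F_q\to\{b_0,b_1\}$ such that, with
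$$
R=\{(u,\beta(u)):u\in\F_q\}\cup\{(\alpha(v),v):v\in\F_q\},
$$
every given pair has at least $|\cF|/160$ lines in $\cF$ that miss $R\setminus\{P\}$.
\end{lem}

\begin{proof}
Choose all values of $\alpha$ and $\beta$ independently and uniformly, and fix a pair $(P,\cF)$. Say that $\ell\in\cF$ \emph{uses} the variable $\beta(u)$ if it contains a point $(u,b_i)\ne P$, and uses $\alpha(v)$ if it contains a point $(a_i,v)\ne P$. Since $\ell$ is oblique, it uses at most four variables, and it misses $R\setminus\{P\}$ exactly when each of them takes one prescribed value. This has probability at least $1/16$.

Each variable is used by at most two lines through $P$. We can therefore greedily select at least $|\cF|/5$ lines that use disjoint sets of variables. The number of selected lines missing $R\setminus\{P\}$ is a sum of independent indicators, with mean $\mu\ge|\cF|/80\ge25\log q$. By Chernoff's inequality, it is less than $\mu/2$ with probability at most $e^{-\mu/8}\le q^{-3}$. A union bound finishes the proof.
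\end{proof}

\begin{prop}\label{prop:grid}
Let $A\times B$ be an isolated grid with $|A|\ge2$ and $|B|\ge\max\{500|A|^2,D+1\}$. Then $\PG(2,q)$ has an irredundant cover of size $k$ for every integer $k$ with
$$
2q-1\le k\le 2q+|A||B|/4.
$$
\end{prop}

\begin{proof}
The sizes $2q-1$ and $2q$ lie in the interval of \cite{IM91}, so let $k>2q$. Fix distinct $a_0,a_1\in A$ and distinct $b_0,b_1\in B$. Apply Lemma~\ref{lem:reserve} to the following pairs:
\begin{itemize}
\item for each $P=(a,b)\in A\times B$, the lines through $P$ whose slope isolates $a$ and is not $1$;
\item for each $P=(a_0,c)$ with $c\in B$, the lines joining $P$ to a point of $\{a_1\}\times B$ whose slope is neither $0$ nor $1$.
\end{itemize}
A line in one of these families is \emph{clear} if it misses $R\setminus\{P\}$.

Let $t=|A|-1$. We choose clear lines $L_1,\dots,L_t$ of the second kind, where $L_i$ joins $(a_0,c_i)$ to $(a_1,c_i')$. Let $E_i$ be the set of second coordinates of the $|A|$ points of $L_i\cap(A\times\F_q)$. At step $i$, put
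$$
U=\{b_0,b_1,c_1,c_1',\dots,c_{i-1},c_{i-1}'\},\qquad E=E_1\cup\dots\cup E_{i-1}.
$$
Choose $c_i\in B\setminus(U\cup E)$, and then choose $L_i$ to miss $(A\times U)\cup(\{a_1\}\times E)$. This is possible because the latter set does not contain $(a_0,c_i)$ and has at most $3|A|^2<(|B|-2)/160$ points.

The elements $b_0,b_1,c_1,c_1',\dots,c_t,c_t'$ are now distinct, and $E_i$ contains none of them except $c_i$ and $c_i'$. Hence they all belong to
$$
B^*=B\setminus\bigcup_{i=1}^t\big(E_i\setminus\{c_i,c_i'\}\big).
$$
We have $|B^*|\ge|B|-|A|^2$, and $L_i$ meets $A\times B^*$ exactly in $(a_0,c_i)$ and $(a_1,c_i')$.

Put $x=k-2q$. We choose a subgrid $A'\times B'$ and an integer $j\ge0$ with
$$
x=(|A'|-1)(|B'|-1)-j.
$$
If $x<|B|$, take $j=0$, $A'=\{a_0,a_1\}$, and any $B'\subseteq B$ of size $x+1$ containing $b_0,b_1$. Otherwise take $A'=A$ and write $x=ty-j$ with $0\le j<t$. Then
$$
2t+2\le y+1\le |B|/2+2\le|B^*|,
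$$
so we can take $B'\subseteq B^*$ of size $y+1$ containing $b_0,b_1$ and all the $c_i,c_i'$.

Our cover consists of the line at infinity, the vertical lines $\{u\}\times\F_q$ with $u\notin A'$, the horizontal lines $\F_q\times\{v\}$ with $v\notin B'$, the lines $L_1,\dots,L_j$, and one clear line of the first kind for each of the remaining $|A'||B'|-2j$ points of $A'\times B'$. Its size is
$$
1+(q-|A'|)+(q-|B'|)+|A'||B'|-j=k.
$$

It remains to find private points. Each point of $A'\times B'$ is covered exactly once, which accounts for the oblique lines. These lines contain no point of $R$ outside $A'\times B'$. Hence $(u,\beta(u))$ is private to its vertical line for $u\notin A'$, and $(\alpha(v),v)$ is private to its horizontal line for $v\notin B'$. Finally, the point at infinity of slope $1$ is private to the line at infinity.
\end{proof}

\section{Isolated grids in large characteristic}\label{sec3}

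The construction in this section uses Pohoata's idea \cite{P26} of reducing elements of trace zero in a totally real field modulo a split prime. We combine it with Behrend's choice of lattice points on a sphere \cite{B46}. To treat every prime, we use multiquadratic fields.

\begin{lem}\label{lem:ring}
Let $n=2^s$. There is a constant $c=c(n)\ge1$ such that for every prime $p>c$ there exist a ring $\cO\subset\mathbb R$, a $\Z$-basis of $\cO$ of size $n$ containing $1$, and a ring homomorphism $\varphi\colon\cO\to\F_p$ with the following properties. Here $\|x\|$ is the largest absolute value of a coordinate of $x$, and $\tau(x)$ is the coefficient of $1$ in $x$.
\begin{enumerate}
\item[(a)] $\|xy\|\le c\|x\|\|y\|$ for all $x,y\in\cO$.
\item[(b)] $\tau(x^2)>0$ for all $x\ne0$.
\item[(c)] $\varphi(x)\ne0$ whenever $0<\|x\|<p^{1/n}/c$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\ell_1,\dots,\ell_{2s}$ be the first $2s$ primes, and let $c=n\ell_1\cdots\ell_{2s}$. For each $i$, at least one of $\ell_{2i-1}$, $\ell_{2i}$, $\ell_{2i-1}\ell_{2i}$ is a square modulo $p$; call it $r_i$. The $r_i$ are pairwise coprime squarefree integers greater than $1$, so their square roots generate a field of degree $n$.

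Let $\cO=\Z[\sqrt{r_1},\dots,\sqrt{r_s}]$, with basis $e_I=\sqrt{r_I}$, where $r_I=\prod_{i\in I}r_i$. Define $\varphi$ by sending $\sqrt{r_i}$ to a square root of $r_i$ in $\F_p$. The identity $e_Ie_J=r_{I\cap J}e_{I\triangle J}$ gives (a). It also gives $\tau(x^2)=\sum r_Ix_I^2$ for $x=\sum x_Ie_I$, and hence (b).

The $n$ conjugates of $x$ lie in $\cO$ and have absolute value at most $c\|x\|$. For $x$ as in (c), their product is therefore a nonzero integer of absolute value less than $p$. Its image under $\varphi$ is nonzero, so $\varphi(x)\ne0$.
\end{proof}

\begin{prop}\label{prop:large}
For every $\varepsilon>0$ there is $\delta>0$ such that, if $q=p^h$ is sufficiently large and $h\le p^\delta$, then $\PG(2,q)$ has irredundant covers of all sizes in $[2q-1,q^{3/2-\varepsilon}]$.
\end{prop}

\begin{proof}
Fix a power of two $n\ge8$ with $5/n<\varepsilon$, and let $\delta=1/n^2$. The hypotheses force $p$ to be large. In the notation of Lemma~\ref{lem:ring}, put
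$$
Y=\bigg\lfloor\frac{p^{1/n}}{4c}\bigg\rfloor,\qquad X=\bigg\lfloor\sqrt{\frac{Y}{2chD}}\bigg\rfloor.
$$
Since $hD=O(p^{2\delta}\log p)$, we have $D<p$ and $Y/(2chD)\ge p^{1/n-4\delta}$.

For $\mathbf x,\mathbf y\in\cO^h$, write $\mathbf x\cdot\mathbf y=\sum x_iy_i$. If $\|x_i\|\le X$ for all $i$, then $\tau(\mathbf x\cdot\mathbf x)$ is an integer in $[0,Y)$. It is therefore constant on a set $\Sigma$ of such vectors with
$$
|\Sigma|\ge\frac{(2X+1)^{nh}}{Y}\ge q^{1/2-2n\delta}p^{-1/n}\ge q^{1/2-3/n}.
$$
Shrink $\Sigma$ to size $\lceil q^{1/2-3/n}\rceil$.

Let $(\omega_i)$ and $(\omega_i^*)$ be dual bases of $\F_q$ for the trace $\Tr\colon\F_q\to\F_p$. Define
$$
a(\mathbf x)=\sum_{i=1}^h\varphi(x_i)\omega_i,\qquad s(\mathbf x)=\sum_{i=1}^h\varphi(x_i)\omega_i^*.
$$
Let $B_0=\{w\in\cO:\tau(w)=0,\ \|w\|\le Y\}$, and put
$$
A=a(\Sigma),\qquad B=\{b\in\F_q:\Tr(b)\in\varphi(B_0)\}.
$$
By Lemma~\ref{lem:ring}(c), $|A|=|\Sigma|$ and $|B|=p^{h-1}(2Y+1)^{n-1}\ge q^{1-2/n}$.

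Let $\mathbf x\ne\mathbf y$ lie in $\Sigma$, let $\lambda\in\{1,\dots,D\}$, and put $z=\lambda\,\mathbf x\cdot(\mathbf y-\mathbf x)$. Then $\|z\|\le2chDX^2\le Y$. Since $\tau(\mathbf x\cdot\mathbf x)=\tau(\mathbf y\cdot\mathbf y)$, Lemma~\ref{lem:ring}(b) gives
$$
\tau(z)=-\tfrac{\lambda}{2}\,\tau\big((\mathbf x-\mathbf y)\cdot(\mathbf x-\mathbf y)\big)<0.
$$
The element $\lambda s(\mathbf x)(a(\mathbf y)-a(\mathbf x))$ has trace $\varphi(z)$. If it belonged to $B-B$, we would have $\varphi(z-w+w')=0$ for some $w,w'\in B_0$. As $\|z-w+w'\|\le3Y$, this would force $z=w-w'$ and $\tau(z)=0$, a contradiction.

In particular $s(\mathbf x)\ne0$, and the $D$ distinct slopes $\lambda s(\mathbf x)$ isolate $a(\mathbf x)$. Proposition~\ref{prop:grid} now applies, and $|A||B|/4\ge q^{3/2-5/n}/4\ge q^{3/2-\varepsilon}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:all}}\label{sec4}

In small characteristic we represent $\F_q$ by polynomials over $\F_p$ and impose conditions modulo many irreducible polynomials, in the spirit of Ruzsa's lifting of modular constructions \cite{R84}. The local conditions come from an elliptic quadric, as do the examples over cubic extensions in \cite{S05}.

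\begin{lem}\label{lem:local}
Let $r$ be a prime power, and let $\Tr\colon\F_{r^3}\to\F_r$ be the trace. There are elements $x_z\in\F_{r^3}$ and $\nu_z\in\F_{r^3}^*$, indexed by $z\in\F_{r^2}$, such that the $\nu_z$ lie in distinct cosets of $\F_r^*$ and
$$
\Tr\big(\nu_z(x_{z'}-x_z)\big)\ne0\qquad\text{whenever }z'\ne z.
$$
\end{lem}

\begin{proof}
Identify $\F_{r^3}$ with $\F_{r^2}\oplus\F_r$ as a vector space over $\F_r$, and let $x_z=(z,z^{r+1})$. Let $\nu_z$ represent, through the trace form, the linear functional $(w,t)\mapsto t-z^rw-zw^r$. Its value at $x_{z'}-x_z$ is $(z'-z)^{r+1}$. These functionals are distinct and all take the value $1$ at $(0,1)$, so no two are proportional.
\end{proof}

To find slopes of small degree, we use Weil's bound for Dirichlet characters of $\F_p[T]$; see \cite[Theorem~2.1]{W97}. For monic $f$, let $\Lambda(f)=\deg P$ if $f$ is a power of an irreducible polynomial $P$, and let $\Lambda(f)=0$ otherwise. The sum of $\Lambda(f)$ over all monic $f$ of degree $d$ is $p^d$.

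\begin{lem}[Weil]\label{lem:weil}
If $\chi$ is a non-trivial Dirichlet character modulo $F\in\F_p[T]$ and $d\ge1$, then
$$
\bigg|\sum_{f\text{ monic},\ \deg f=d}\Lambda(f)\chi(f)\bigg|\le(\deg F-1)p^{d/2}.
$$
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
By Proposition~\ref{prop:large} with $\varepsilon=3/10$, we may assume that $p\le h^{O(1)}$. Then $h$ is large and $D\le h^2$. Let $r=p^e$ be the least power of $p$ with $r\ge h$, so that $r\le h^{O(1)}$. Let $n\ge1$ be the largest integer with $r^{5n}\le q/h^4$, and put $d=h-3en$. Then
$$
n\le r/5,\qquad p^d\ge h^4r^{2n},\qquad r^n\ge q^{1/5}h^{-O(1)}.
$$

There are at least $r^3/(6e)\ge n$ monic irreducible polynomials of degree $3e$ over $\F_p$. Choose $n$ of them, let $F$ be their product, and identify $\F_p[T]/(F)$ with $\F_{r^3}^n$. The subgroup $H=(\F_r^*)^n$ of the unit group has index
$$
I=(r^2+r+1)^n\le r^{2n}(1+2/r)^n\le2r^{2n}.
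$$

For a coset $C$ of $H$, let $\psi(C)$ be the sum of $\Lambda(f)$ over the monic $f$ of degree $d$ whose residue lies in $C$. The total $\Psi=\sum_C\psi(C)$ is at least $p^d-\deg F\ge p^d/2$. Parseval's identity for the characters trivial on $H$, together with Lemma~\ref{lem:weil}, gives
$$
\sum_C\big(\psi(C)-\Psi/I\big)^2\le h^2p^d.
$$
Call $C$ \emph{good} if $\psi(C)\ge p^d/(4I)$. The number of cosets that are not good is at most $16h^2I^2/p^d\le r^{2n}/2$. Since $\Lambda(f)\le h$, a good coset contains the residues of at least $h^3/8\ge D$ monic polynomials of degree $d$.

For $\mathbf z\in\F_{r^2}^n$, let $a_{\mathbf z}$ be the polynomial of degree less than $3en$ with residue $(x_{z_1},\dots,x_{z_n})$, and let $C_{\mathbf z}=(\nu_{z_1},\dots,\nu_{z_n})H$. By Lemma~\ref{lem:local}, these polynomials are distinct, and so are these cosets. Write $\F_q=\F_p(\theta)$. Evaluation at $\theta$ is a bijection from the polynomials of degree less than $h$ to $\F_q$. Define
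\begin{align*}
A&=\{a_{\mathbf z}(\theta):C_{\mathbf z}\text{ is good}\},\\
B&=\{g(\theta):\deg g<h,\text{ and all $n$ components of $g\bmod F$ have trace $0$ in $\F_r$}\}.
\end{align*}
Then $r^{2n}/2\le|A|\le r^{2n}$, and $B$ is an additive subgroup of size $q/r^n\ge h^4r^{4n}$.

Let $f$ be monic of degree $d$ with residue in $C_{\mathbf z}$, and let $\mathbf z'\ne\mathbf z$. The polynomial $g=f\cdot(a_{\mathbf z'}-a_{\mathbf z})$ has degree less than $h$. If $z_i'\ne z_i$, then its $i$-th component has nonzero trace by Lemma~\ref{lem:local}. Hence $g(\theta)\notin B=B-B$. Thus each $a_{\mathbf z}(\theta)\in A$ is isolated by at least $D$ distinct slopes $f(\theta)$. Proposition~\ref{prop:grid} applies, and $|A||B|/4\ge qr^n/8\ge q^{6/5-\varepsilon}$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:top} and Theorem~\ref{thm:main}}\label{sec5}

Until the last paragraph of this section, we work in an arbitrary projective plane of order $q$. We need the following standard second moment estimate.

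\begin{lem}\label{lem:var}
Let $Z$ be a nonempty set of points. At most $9q^3/|Z|$ lines contain fewer than $|Z|/(3q)$ points of $Z$. The dual statement also holds.
\end{lem}

\begin{proof}
The mean of $|\ell\cap Z|$ over all lines is $\mu=(q+1)|Z|/(q^2+q+1)\ge2|Z|/(3q)$. Counting pairs gives $\sum_\ell|\ell\cap Z|^2=|Z|^2+q|Z|$, so $\sum_\ell(|\ell\cap Z|-\mu)^2\le q|Z|$. Each line in question contributes at least $(|Z|/(3q))^2$ to this sum.
\end{proof}

The plan is to shrink a given cover in jumps of size about $\sqrt q$, by making the lines of a pencil available one at a time. Beforehand we install switches that fill in the jumps. Each switch exchanges a prescribed number of lines for a single line.

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Let $\delta>0$ be small and put $Q=q^\delta$. We write $x\lesssim y$ if $x\le Q^Cy$ for all large $q$, where $C$ is an absolute constant. In particular, $\log q\lesssim1$.

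Let $\cC$ be an irredundant cover of size $m\ge q^{3/2}/Q$, and choose a private point $\pi(L)$ for each $L\in\cC$. Call a point \emph{light} if it lies on fewer than $m/(3q)$ lines of $\cC$. By Lemma~\ref{lem:var}, there are at most $9q^3/m\le9Qq^{3/2}$ light points. They include the points of $\pi(\cC)$, so $m\le3q^{3/2}$.

\medskip
\noindent\emph{Step 1: the pencil and some subfamilies of $\cC$.}
By averaging, there is a point $O$ such that only $O(Q^2q^2)$ ordered pairs of light points other than $O$, equal or not, are collinear with $O$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:light}
\text{any set of at most $3q/Q^5$ lines through $O$ covers $O\big((q/Q)^{3/2}\big)$ light points.}
\end{equation}
Set aside the $\lceil q/Q^5\rceil$ lines through $O$ that contain the most points of $\pi(\cC)$, and let $\cV$ consist of the other lines through $O$. Let $\cA$ be the set of $L\in\cC$ for which $\pi(L)$ is on no line of $\cV$. Then $|\cA|\gtrsim q^{3/2}$. Put
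$$
R=\lceil18Q^5q^2/|\cA|\rceil\lesssim q^{1/2}.
$$

Split $\cA$ uniformly at random into $\cA_1$ and $\cA_2$. Call a point \emph{weak} if it lies on fewer than three lines of $\cA_1$. A point on $j$ lines of $\cA$ is weak with probability at most $(j+1)^22^{-j}$. We may therefore fix a splitting in which both parts have size at least $|\cA|/3$ and every weak point lies on at most $10\log q$ lines of $\cA$. By Lemma~\ref{lem:var}, there are $\lesssim q^{3/2}$ weak points. Hence there is a family $\cB\subseteq\cA_2$ with $|\cB|\gtrsim q^{3/2}$, each of whose lines contains $\lesssim1$ weak points.

For each point $z$ that is not weak, choose three lines of $\cA_1$ through $z$. Their images under $\pi$ are the \emph{witnesses} of $z$. Note that all points of $\pi(\cC)$ are weak.

Call a line \emph{rich} if it contains at least $|\cB|/(3q)$ points of $\pi(\cB)$. All but $\lesssim q^{3/2}$ lines are rich. Call a point \emph{poor} if at least half of the lines through it are not rich. Any $b\le q/4$ poor points lie on at least $bq/4$ distinct lines that are not rich, so there are $\lesssim q^{1/2}$ poor points. For each poor point that lies on some line of $\cA$, choose one such line as its \emph{guardian}. Let $G$ be the set of points $\pi(L)$ with $L$ a guardian.

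\medskip
\noindent\emph{Step 2: the switches.}
Choose positive integers $r_1,\dots,r_n\le|\cB|/(4q)$, with $n\lesssim1$, whose subset sums include $0,1,\dots,R$. Consecutive powers of two, with the largest one repeated, will do. We claim that there are distinct rich lines $W_1,\dots,W_n$ whose union $W$ has the following properties:
\begin{enumerate}
\item[(i)] $W$ contains no poor point and no point of $G$;
\item[(ii)] $W$ contains $\lesssim q^{1/2}$ weak points;
\item[(iii)] among the points that lie in $W$ or on a line $L\in\cB$ with $\pi(L)\in W$, only $\lesssim q^{1/2}$ have a witness in $W$.
\end{enumerate}

Choose the $W_j$ independently and uniformly. They are distinct and rich and satisfy (i), except with probability $\lesssim q^{-1/2}$. The expected count in (ii) is $\lesssim q^{1/2}$. Two distinct points both lie in $W$ with probability $O(n^2/q^2)$. Apply this to the $O(q^2)$ pairs formed by a point and one of its witnesses, and to the $O(q^{5/2})$ pairs, counted with multiplicity, formed by $\pi(L)$ and a witness of a point of $L\in\cB$. The points of a pair of the second type are distinct because $\cB\cap\cA_1=\emptyset$. Thus the expected count in (iii) is also $\lesssim q^{1/2}$, and Markov's inequality proves the claim.

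On each $W_j$ choose $r_j+1$ points of $\pi(\cB)$ that lie on no other $W_i$. We call them \emph{switch points}, and we let $\cX_j\subseteq\cB$ be the corresponding set of lines. Let $S$ be the set of points that lie in $W$ or on a line of some $\cX_j$, excluding the switch points. Let $T$ consist of the points of $S$ that are not weak and have no witness in $W$. By (ii), (iii), and the choice of $\cB$,
\begin{equation}\label{eq:ST}
|T|\lesssim q^{3/2},\qquad|S\setminus T|\lesssim q^{1/2}.
\end{equation}

\medskip
\noindent\emph{Step 3: covering $S$ by indispensable lines.}
We build a set $\cN$ of \emph{new} lines, each of which is primary or secondary, and a set $\cY\subseteq\cB$ of discarded lines. Both sets start empty. Each new line is drawn through a prescribed point, called its \emph{base}. At any time, the \emph{protected} points are the bases used so far and the points of
$$
G\cup(\pi(\cA)\cap W)\cup\pi(\cY).
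$$
An \emph{anchor} is either a primary line, or a line $L\in\cA$ such that $\pi(L)$ is neither in $W$ nor on a new line.

As long as some $z\in S$ lies on no anchor, we perform the following round.
\begin{itemize}
\item Draw a rich \emph{primary} line with base $z$ that contains a point $\pi(L)\ne z$, where $L\in\cB$ and $\pi(L)$ is on no earlier new line. Add $L$ to $\cY$.
\item While some weak point of $L$ lies on no new line, draw a \emph{secondary} line with that point as its base.
\end{itemize}
Every new line is also required to contain no protected point other than its base. A line meeting the relevant requirements is \emph{admissible}.

We record some consequences of these rules. A secondary base is not in $\pi(\cC)$. A primary base that is in $\pi(\cC)$ must lie in $W$, and it is not a switch point. The points of $G\cup\pi(\cY)$ lie outside $W$. Hence no switch point, no point of $G\cup\pi(\cY)$, and no witness of a point of $T$ is ever a base. In particular, the guardians remain anchors. A poor point of $S$ lies on a line of $\cA$ by (i), and so it has a guardian. Thus primary bases are not poor. Finally, a point is a base at most twice, and an admissible line avoids all earlier bases other than the current one. So each line is admissible in at most two steps.

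We now specify the choices. For a line $\ell$, let $\omega(\ell)$ be the number of $z\in T$ with at least two witnesses on $\ell$, so that $\sum_\ell\omega(\ell)\le3|T|$. For $z\in T$, let $\eta(z)$ be the number of steps so far whose line contains a witness of $z$. Put $\Phi=\sum_{z\in T}q^{\eta(z)/3}$. At each step, if $\cF$ is the set of admissible lines, we choose $\ell\in\cF$ such that
\begin{equation}\label{eq:choice}
|\ell\cap\pi(\cC)|\le1+\frac{12m}{q},\qquad
\omega(\ell)\le\frac{12}{q}\sum_{\ell'\in\cF}\omega(\ell'),\qquad
\sum_{\substack{z\in T\text{ with a}\\ \text{witness on }\ell}}q^{\eta(z)/3}\le\frac{36\Phi}{q}.
\end{equation}
If $|\cF|\ge q/3$, then such a line exists. Indeed, the lines of $\cF$ meet only in the base, so by Markov's inequality each condition fails for at most a quarter of them.

We check that $|\cF|\ge q/3$ during the first $q^{3/5}$ steps. The protected points exclude $O(q^{3/5})$ lines through the base, which settles the secondary case. A primary base $z$ lies on more than $q/2$ rich lines. By \eqref{eq:choice}, the earlier new lines contain $O(q^{11/10})$ points of $\pi(\cB)$. Hence only $\lesssim q^{3/5}$ rich lines through $z$ have all their points of $\pi(\cB)\setminus\{z\}$ on earlier new lines. This settles the primary case.

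During these steps, \eqref{eq:choice} gives
$$
\sum_{\ell\in\cN}\omega(\ell)\le\frac{72|T|}{q},\qquad \Phi\le|T|\big(1+36q^{-2/3}\big)^{q^{3/5}}\le2|T|.
$$
If $z\in T$ lies on no anchor, then all three of its witnesses are on new lines. So either two of them are on the same new line, or $\eta(z)\ge3$. At most $74|T|/q$ points of $T$ are of this kind. Different rounds have different primary bases, so by \eqref{eq:ST} there are $\lesssim q^{1/2}$ rounds. Each round takes $\lesssim1$ steps. For small $\delta$, the procedure therefore stops before step $q^{3/5}$, with
$$
|\cN|+|\cY|\lesssim q^{1/2}.
$$
At that time every point of $S$ lies on an anchor.

\medskip
\noindent\emph{Step 4: operating the switches.}
Let $\cU=(\cC\setminus\cY)\cup\cN$. A point missed by $\cC\setminus\cY$ is a weak point of a line of $\cY$, so it lies on a new line. Thus $\cU$ is a cover. We claim that
\begin{equation}\label{eq:switch}
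\begin{gathered}
\text{if $\cG\subseteq\cU\cup\cV$ is an irredundant cover, then there are}\\
\text{irredundant covers of all sizes from $|\cG|-R$ to $|\cG|$.}
\end{gathered}
\end{equation}

Every anchor has a point outside $W$ that lies on no other line of $\cU\cup\cV$. For an anchor $L\in\cA$ this is $\pi(L)$, and for a primary line it is the point $\pi(L)$ chosen in its round. Likewise, if $L\in\cX_j$, then $L$ is the only line of $\cU\cup\cV$ through $\pi(L)$. Hence $\cG$ contains all anchors and all the $\cX_j$.

Let $J\subseteq\{1,\dots,n\}$, and replace $\cX_j$ by $W_j$ in $\cG$ for each $j\in J$. The result is a cover, because the anchors cover $S$. The anchors keep the private points just described. The inserted lines $W_j$ and the lines of the remaining $\cX_j$ have switch points as private points. Any other line has a private point in $\cG$ that is on no anchor and is not a switch point. Such a point is outside $W$, so it remains private. The new cover is therefore irredundant, and its size is $|\cG|-\sum_{j\in J}r_j$. This proves \eqref{eq:switch}.

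\medskip
\noindent\emph{Step 5: the descent.}
By (ii) and \eqref{eq:choice}, only $\lesssim q$ points of $\pi(\cC)$ lie in $W$ or on new lines. So there are at least $|\cA|/2$ anchors. By Lemma~\ref{lem:var}, at most $18q^3/|\cA|$ points lie on no anchor. Let $V_1,\dots,V_N$ be the lines of $\cV$ that contain at most $R$ such points. By the definition of $R$, they include all but at most $3q/Q^5$ of the lines through $O$.

For $0\le t\le N$, let $g(t)$ be the least size of a cover contained in $\cU\cup\{V_1,\dots,V_t\}$. A cover of this size is irredundant. It contains all anchors, and $V_t$ is not an anchor because it misses $\pi(\cA)$. If the cover uses $V_t$, we can therefore replace $V_t$ by at most $R$ lines of $\cU$. Hence
$$
g(t)\le g(t-1)\le g(t)+R\qquad(1\le t\le N).
$$
By \eqref{eq:switch}, every integer from $g(N)$ to $g(0)$ is the size of an irredundant cover.

A cover contained in $\cU$ includes every $L\in\cC$ for which $\pi(L)$ is on no new line. Thus $m-g(0)\lesssim q$, and $g(0)\ge m-q^{1+\varepsilon}$ if $\delta$ is small enough.

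To bound $g(N)$, start with $V_1,\dots,V_N$. Add one line of $\cU$ for each light point that they miss, and one for each of the at most $|\cY|^2$ points that lie on two or more lines of $\cY$. Every point still uncovered lies on a proportion at least $1/(4q)$ of the lines of $\cC\setminus\cY$. By a union bound, $\lceil12q\log q\rceil$ random lines of $\cC\setminus\cY$ cover all these points with positive probability. In view of \eqref{eq:light},
$$
g(N)\le O\big((q/Q)^{3/2}\big)+|\cY|^2+O(q\log q)\le q^{3/2}/Q
$$
for small $\delta$ and large $q$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta_1$ be the constant that Theorem~\ref{thm:top} provides for $\varepsilon$. Apply Proposition~\ref{prop:large} with $\frac12\min\{\varepsilon,\delta_1\}$ in place of $\varepsilon$, and let $\delta$ be the resulting constant. The proposition gives $M(q)\ge q^{3/2-\varepsilon}$ and all sizes from $2q-1$ to $q^{3/2-\delta_1}$. Theorem~\ref{thm:top} with $m=M(q)$ gives the remaining sizes.
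\end{proof}

\section{Remarks and open questions}\label{sec6}

\begin{rem}
For the orders in Theorem~\ref{thm:main}, we leave undecided the sizes below $2q-1$ and those within $q^{1+\varepsilon}$ of $M(q)$, as well as the exact value of $M(q)$. Gaps can occur at both ends of the spectrum. Blokhuis's bound gives one at the lower end. For large square $q$, Blokhuis and Metsch \cite{BM93} showed that the size $M(q)-1=q\sqrt q$ does not occur, so some loss in Theorem~\ref{thm:top} is necessary. We do not know whether $q^{1+\varepsilon}$ can be replaced by $O(q)$.
\end{rem}

\begin{rem}
For non-square $q$ of small characteristic, our results do not cover the range between $q^{6/5-\varepsilon}$ and $q^{3/2-\delta}$. Is every integer from $2q-1$ to $(1-o(1))M(q)$ the size of a minimal blocking set for these orders too? It would also be interesting to decide whether $M(2^h)=2^{(3/2-o(1))h}$ for prime $h$.
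\end{rem}

\end{document}
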